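\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Tow}{Tow}

\title{Popular progression differences and the Roth function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Green, if $\beta<\alpha^3$ and $N$ is large, then every subset of $\{1,\dots,N\}$ of density $\alpha$ contains $\beta N$ three-term arithmetic progressions with the same nonzero common difference. For all $\beta\le\alpha^3/2$, we give an asymptotic formula for the tower height of the threshold on $N$, as an integral involving the extremal function in Roth's theorem. In particular, a tower of height $\Omega(\sqrt{\log(1/\alpha)})$ is needed even for $\beta=\alpha^{100}$, and no tower of bounded height gives more than the bound suggested by Behrend's construction. We also prove the corresponding formula in $\F_p^n$ for every odd prime $p$. This settles a conjecture of Fox and Pham on the primes $p<19$, including the cap set case $p=3$.
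\end{abstract}

\section{Introduction}

Let $r_3(x)$ be the largest size of a set of positive integers up to $x$ with no nontrivial three-term arithmetic progression. Roth \cite{Roth} proved that $r_3(x)=o(x)$. It will be convenient to record the saving on a logarithmic scale, by setting
\[
\psi(u)=\log\frac{2^{u+1}}{r_3(2^u)}\qquad(u\ge0).
\]
Behrend's construction \cite{Beh} and the work of Kelley and Meka \cite{KM}, as refined by Bloom and Sisask \cite{BS}, show that
\begin{equation}\label{eq:roth}
\Omega(u^{1/9})\le\psi(u)\le O(u^{1/2})\qquad(u\ge1).
\end{equation}

For an odd prime $p$, the largest size $r_3(\F_p^k)$ of a progression-free subset of $\F_p^k$ is supermultiplicative in $k$. So there is a constant $\gamma_p$ with
\[
p^{(1-\gamma_p-o(1))k}\le r_3(\F_p^k)\le p^{(1-\gamma_p)k}.
\]
The polynomial method of Croot, Lev and Pach \cite{CLP} and Ellenberg and Gijswijt \cite{EG} gives $\gamma_p=\Omega(1/\log p)$; see \cite{BCC}. In the other direction, $p^{1-\gamma_p}\ge(p+1)/2$ by a variant of Behrend's construction \cite{ASU}, and $3^{1-\gamma_3}\ge2.217$ by a construction of Edel \cite{Edel}. Hence
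\begin{equation}\label{eq:gamma}
0<\gamma_p<1/3\quad\text{for every odd prime $p$},\qquad \gamma_p=\Theta(1/\log p).
\end{equation}

Behrend's construction also gives sets of integers of density $\alpha$ whose density of progressions is only $\alpha^{\Omega(\log(1/\alpha))}$. Green \cite{Green} used his arithmetic regularity lemma to show that a single common difference always does much better. This answered a question of Bergelson, Host and Kra \cite{BHK}.

\begin{thm}[Green \cite{Green}]\label{thm:green}
For $0<\beta<\alpha^3$ there is a least positive integer $N(\alpha,\beta)$ with the following property. If $N\ge N(\alpha,\beta)$ and $A\subset\{1,\dots,N\}$ has at least $\alpha N$ elements, then for some $d\ne0$ there are at least $\beta N$ values of $x$ with $x,x+d,x+2d\in A$. The same holds in $\F_p^n$, with $N=p^n$, from some least dimension $n_p(\alpha,\beta)$ on.
\end{thm}

The regularity lemma gives tower-type bounds, and Fox and Pham \cite{FP1} discovered that here they cannot be avoided. For fixed $\alpha\le1/2$ and $\beta\to\alpha^3$, they showed that $n_p(\alpha,\beta)$ is a tower of height $\Theta(\log(1/(\alpha^3-\beta)))$. Fox, Pham and Zhao \cite{FPZ} proved the analogue in the integers. Their lower bound requires $\alpha^3-\beta\le\alpha^{12}$, so it concerns a very fine approximation to the random bound. It leaves open whether a tower is needed to obtain half the random bound, or a polynomial bound such as $\alpha^{100}$. In vector spaces, Fox and Pham \cite{FP2} determined the tower height in such ranges up to a constant factor when $p\ge19$, and conjectured that their estimates hold for $p<19$ as well.

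We find the tower height asymptotically for all $\beta\le\alpha^3/2$, both in the integers and over every odd prime field. Put $\Tow(0,x)=x$ and $\Tow(h+1,x)=2^{\Tow(h,x)}$. Let $h(\alpha,\beta)$ be the least integer $h\ge0$ with $N(\alpha,\beta)\le\Tow(h,1/\beta)$.

\begin{thm}\label{thm:Z}
For each $\epsilon>0$ there is $C$ such that, for $0<\alpha\le1/2$ and $0<\beta\le\alpha^3/2$,
\[
|h(\alpha,\beta)-H|\le\epsilon H+C,\qquad\text{where}\qquad
H=\frac12\int_{\log(\alpha^3/\beta)}^{\log(\alpha/\beta)}\frac{du}{\psi(u)}.
\]
\end{thm}

The next statement follows on inserting \eqref{eq:roth} and the elementary estimate \eqref{eq:psi} below.

\begin{cor}\label{cor:Z}
For $0<\alpha\le1/2$ and $0<\beta\le\alpha^3/2$,
\[
\Omega\left(\frac{\log(1/\alpha)}{\sqrt{\log(1/\beta)}}\right)-O(1)\le h(\alpha,\beta)\le O\left(\log^{8/9}(1/\alpha)\right).
\]
Moreover, as $\alpha\to0$,
\[
h(\alpha,\alpha^4)=\Theta\left(\frac{\log(1/\alpha)}{\psi(\log(1/\alpha))}\right).
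\]
\end{cor}

Thus every polynomial bound $\beta=\alpha^{O(1)}$ requires a tower of height $\Omega(\sqrt{\log(1/\alpha)})$. If $N(\alpha,\beta)$ is at most a tower of bounded height in $1/\beta$, then $\beta\le\alpha^{\Omega(\log(1/\alpha))}$. So the tower in Green's theorem is needed for any improvement on the shape of Behrend's bound. The upper bound in the corollary improves on the height $O(\log(1/\alpha))$ given by \cite{FPZ}. The last assertion shows that closing the remaining gap is the same problem as finding the order of $\psi$. For example, $\psi(u)=\Theta(\sqrt u)$ if and only if $h(\alpha,\alpha^4)=O(\sqrt{\log(1/\alpha)})$. Since a four-term progression begins with a three-term progression, the lower bound also applies to the popular difference theorem of Green and Tao \cite{GT}.

In vector spaces, let $h_p(\alpha,\beta)$ be the least integer $h\ge0$ with $p^{n_p(\alpha,\beta)}\le\Tow(h,1/\beta)$.

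\begin{thm}\label{thm:V}
For each odd prime $p$ and $\epsilon>0$ there is $C$ such that, for $0<\alpha\le1/2$ and $0<\beta\le\alpha^3/2$,
\[
|h_p(\alpha,\beta)-H|\le\epsilon H+C,\qquad\text{where}\qquad
H=\log\left(\frac{\log(\alpha/\beta)}{\log(\alpha^3/\beta)}\right)\Big/\log\left(\frac1{1-2\gamma_p}\right).
\]
\end{thm}

By \eqref{eq:gamma}, the denominator is $\Theta(1/\log p)$. Hence Theorem \ref{thm:V}, together with monotonicity in $\beta$, supplies the lower bounds that were missing in \cite{FP2} for $p<19$, and proves the conjecture made there. For $\beta=\alpha^3/2$ and fixed $p$ the height is $\Theta(\log\log(1/\alpha))$. This is exponentially smaller than the height in the integers.

The obstacle for small primes lies in starting the construction. We overcome it with the following result about spaces of polynomial size.

\begin{thm}\label{thm:poly}
Fix an odd prime $p$, a real number $0<c<1/\gamma_p$ and a positive integer $K$. For every sufficiently small $\delta_0>0$ there is a set $A\subset\F_p^n$ of density $\delta$, with $\Omega(\delta_0)\le\delta\le\delta_0$ and $p^n\ge\delta^{-K}$, in which the density of three-term progressions with common difference $d$ is at most $\delta^c$ for every $d\ne0$.
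\end{thm}

Averaging over all differences already gives the exponent $1+1/\gamma_p$ (see Lemma \ref{lem:supersat}). So, at polynomial size, passing to the most popular difference lowers the exponent by at most one. This bears on the question that led to \cite{FP1,FP2}: does a subset of $\F_3^n$ of density $3^{-(3+o(1))^{-m}n}$ always contain an affine subspace of dimension $m$? A popular difference theorem with exponent $3+o(1)$ at polynomial size would show that it does, whereas Theorem \ref{thm:poly} shows that no such theorem can have exponent below $1/\gamma_3>3.6$. We do not answer the question itself, and we prove nothing new about $\psi$ or $\gamma_p$.

The outline of our proofs is due to Fox and Pham \cite{FP1,FP2}. They introduced the mean cube density increment, its acceleration by supersaturation, and the construction by levels, in which cosets receive random copies of a set with few progressions. Bohr sets and cyclic groups were brought in by Fox, Pham and Zhao \cite{FPZ}. What is new here is the first level of the construction, and a form of the two arguments in which they match. Roughly speaking, in both of them one exponentiation changes the ratio of the mean cube density to $\beta$ from $r_3(M)^2/M$ to $M$. The quantity $H$ counts how many such steps lead from $\alpha^3/\beta$ to $\alpha/\beta$.

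\vspace{0.1cm}
\noindent\textbf{Organization.} Section \ref{sec:prelim} contains the function that counts these steps, and the weak regularity and counting lemma we need. The upper bounds in Theorems \ref{thm:Z} and \ref{thm:V} are proved together in Section \ref{sec:upper}. The lower bounds and Theorem \ref{thm:poly} are proved in Section \ref{sec:lower}.

Logarithms are to base $2$ unless written $\ln$. A $3$-AP is a triple $(x,x+d,x+2d)$, and it is \emph{nontrivial} if $d\ne0$. For a function $f$ on a finite abelian group we write $\Lambda_d(f)=\E_x[f(x)f(x+d)f(x+2d)]$, and we identify sets with their characteristic functions. We speak of the \emph{integer case} and the \emph{vector space case}. In the latter we write $\gamma=\gamma_p$. From now on, implied constants may depend on $p$ and $\epsilon$, but not on $\alpha$ or $\beta$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Counting the steps}

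Put $u_-=\log(\alpha^3/\beta)\ge1$ and $u_+=\log(\alpha/\beta)$. For $u>0$ define
\[
\begin{array}{lll}
\Delta(u)=2\psi(u),&\displaystyle\Phi(u)=\int_1^u\frac{dv}{2\psi(v)}&\text{in the integer case,}\\[12pt]
\displaystyle\Delta(u)=\frac{2\gamma u}{1-2\gamma},\quad&\displaystyle\Phi(u)=\frac{\log u}{\log(1/(1-2\gamma))}\quad&\text{in the vector space case.}
\end{array}
\]
In both cases $H=\Phi(u_+)-\Phi(u_-)$. As $1\le\psi(u)\le u+1$, the function $\Phi$ is increasing and Lipschitz on $[1/2,\infty)$, and
\begin{equation}\label{eq:ratio}
\log(u_+/u_-)=O(H).
\end{equation}

\begin{lem}\label{lem:clock}
For $u,v\ge0$,
\begin{equation}\label{eq:psi}
\psi(u)-2\le\psi(u+v)\le\psi(u)+\psi(v)+2.
\end{equation}
As $u\to\infty$, we have $\psi(v)=(1+o(1))\psi(u)$ uniformly for $|v-u|=O(\psi(u))$. In both cases, if $u\to\infty$ and $u'=u+(1+o(1))\Delta(u)$, then $\Phi(u')-\Phi(u)\to1$.
\end{lem}

\begin{proof}
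The positive integers up to $2^{u+v}$ are covered by at most $4\cdot2^v$ intervals of length $\lfloor2^u\rfloor$, which gives the first inequality. If $S_1\subset\{1,\dots,M_1\}$ and $S_2\subset\{1,\dots,M_2\}$ are progression-free, then so is $\{s_1+2M_1(s_2-1):s_i\in S_i\}$. Hence $\psi(u+v+1)\le\psi(u)+\psi(v)$, and the second inequality follows from the first.

If $|v-u|=O(\psi(u))$, then \eqref{eq:psi} and Behrend's bound give $|\psi(v)-\psi(u)|=O(\sqrt{\psi(u)})$. This is $o(\psi(u))$ by Roth's theorem. The last assertion follows in the integer case, and is immediate in the vector space case.
\end{proof}

\subsection{Weak regularity and counting}

For a set $\Gamma$ of characters of a finite abelian group $G$, let
\[
B(\Gamma,\rho)=\{x\in G:|\chi(x)-1|\le\rho\text{ for all }\chi\in\Gamma\}.
\]
Then $B(\Gamma,\rho)+B(\Gamma,\rho')\subset B(\Gamma,\rho+\rho')$. By the pigeonhole principle, $|B(\Gamma,\rho)|\ge(\rho/8)^{|\Gamma|}|G|$ for $\rho\le1$.

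Let $\eta=\beta/100$, and fix the following data.
\begin{itemize}
\item In the integer case, $G=\Z_q$ with $q$ an odd prime, $\Gamma_0=\{x\mapsto e^{2\pi ix/q}\}$, $\rho_0=\eta$ and $L=\lceil1/\beta\rceil$.
\item In the vector space case, $G=\F_p^n$, $\Gamma_0$ consists of the trivial character, $\rho_0=\eta/p$ and $L=3$. Here, for $\rho\le\rho_0$, the set $B(\Gamma,\rho)$ is the subspace annihilated by $\Gamma$.
\end{itemize}
A \emph{frame} is a triple $(\Gamma,\rho,\sigma)$ with $\Gamma\supset\Gamma_0$, $0<\sigma\le\rho\le\rho_0$ and
\[
|B(\Gamma,\rho+\sigma)|\le(1+\eta)|B(\Gamma,\rho)|.
\]
Its \emph{complexity} is $T=\max(|\Gamma|,1/\sigma)$, so $T\ge100/\beta$. The \emph{average} of $f:G\to[0,1]$ with respect to the frame is the function $a(x)=\E_{y\in B(\Gamma,\rho)}[f(x+y)]$, and the \emph{mean cube density} of the frame is $b=\E_x[a(x)^3]$. If $t\in B(\Gamma,\sigma)$, then all but an $\eta$ fraction of $B(\Gamma,\rho)+t$ lies in $B(\Gamma,\rho)$. Therefore
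\begin{equation}\label{eq:invariant}
|a(x+t)-a(x)|\le\eta\qquad\text{for all }x\in G,\ t\in B(\Gamma,\sigma).
\end{equation}

\begin{lem}\label{lem:frame}
Let $\Gamma\supset\Gamma_0$ and $0<r\le\rho_0$, and put $J=\lceil2\eta^{-1}|\Gamma|\ln(16/r)\rceil$. Then there is a frame $(\Gamma,\rho,r/(2J))$ with $\rho\le r$.
\end{lem}

\begin{proof}
Consider the radii $r/2+ir/(2J)$ for $0\le i\le J$. If the size of the Bohr set grew by a factor more than $1+\eta$ at every step, we would have $(1+\eta)^J<(16/r)^{|\Gamma|}$. This is false.
\end{proof}

The next lemma regularizes $f$ by its large Fourier coefficients, and counts progressions along a short random progression. It costs exactly one exponential.

\begin{lem}\label{lem:refine}
Let $f:G\to[0,1]$ satisfy
\begin{equation}\label{eq:unpopular}
\Lambda_d(f)\le1.01\beta\qquad\text{for all nonzero }d\in B(\Gamma_0,\rho_0).
\end{equation}
Let $(\Gamma,\rho,\sigma)$ be a frame of complexity $T$ with average $a$, and suppose $|G|\ge2^{T^3}$. Put $D=B(\Gamma,\sigma/(4L))$. Choose $x\in G$, $y\in B(\Gamma,\rho)$ and $d_1,d_2\in D$ uniformly and independently, and set
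\[
z_j=x+y+j(d_1-d_2)\qquad(0\le j<L).
\]
Then there is a frame of complexity at most $2^{T^3}$ whose average $g$ has the following properties.
\begin{enumerate}
\item $|\E[g(z_j)\mid x]-a(x)|\le\eta$ for all $j$ and $x$.
\item $\E[g(z_i)g(z_j)g(z_k)]\le1.1\beta$ for each nontrivial $3$-AP $(i,j,k)$ of integers in $[0,L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $32L\le T$, we have $|G|/|D|\le T^{2T}\le2^{T^2}$. Let $\xi=2^{-T^2}/T$. Then
\begin{equation}\label{eq:xi}
\xi|G|/|D|\le\eta,\qquad 1/|D|\le\eta,\qquad\xi\le\sigma/2.
\end{equation}
Write $\widehat f(\chi)=\E_x[f(x)\overline{\chi(x)}]$. Let $\Gamma'$ consist of $\Gamma$ and all $\chi$ with $|\widehat f(\chi)|\ge\xi$. By Parseval's identity, $|\Gamma'|\le2\xi^{-2}$. Lemma \ref{lem:frame} with $r=\xi$ gives a frame $(\Gamma',\rho',\sigma')$ with $\rho'\le\xi$, of complexity at most $2\xi^{-4}\le2^{T^3}$. Let $g$ be its average.

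If $y'\in B(\Gamma',\rho')$, then $y'+j(d_1-d_2)\in B(\Gamma,\sigma)$. So the first property follows from \eqref{eq:invariant}.

For the second property, note that $|\widehat f(\chi)-\widehat g(\chi)|\le2\xi$ for every $\chi$. This holds for $\chi\in\Gamma'$ because $\rho'\le\xi$, and for the other characters because $|\widehat g(\chi)|\le|\widehat f(\chi)|<\xi$. For functions $f_1,f_2,f_3:G\to[-1,1]$ and a character $\chi$,
\[
\E_{x,d\in G}[f_1(x)f_2(x+d)f_3(x+2d)\chi(d)]=\sum_{\omega}\widehat f_1(\chi\omega)\widehat f_2(\chi^{-1}\omega^{-2})\widehat f_3(\omega).
\]
As $|G|$ is odd, the Cauchy--Schwarz inequality bounds this in absolute value by $\min_i\|\widehat f_i\|_\infty$.

The common difference of $(z_i,z_j,z_k)$ is $e=(j-i)(d_1-d_2)$, and $z_i$ is uniform on $G$ and independent of $e$. Multiplication by $j-i$ is invertible on $G$. Hence $\PP(e=0)=1/|D|$, and the density of $e$ with respect to the uniform measure has Fourier coefficients whose absolute values sum to $|G|/|D|$. Expanding this density and replacing $g$ by $f$ one factor at a time gives
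\[
|\E_e[\Lambda_e(g)]-\E_e[\Lambda_e(f)]|\le6\xi|G|/|D|.
\]
We always have $e\in B(\Gamma_0,\rho_0)$. So \eqref{eq:unpopular} and \eqref{eq:xi} give $\E_e[\Lambda_e(g)]\le1.01\beta+7\eta\le1.1\beta$.
\end{proof}

\section{Upper bound}\label{sec:upper}

This section proves the following half of Theorems \ref{thm:Z} and \ref{thm:V}.

\begin{thm}\label{thm:upper}
The heights $h(\alpha,\beta)$ and $h_p(\alpha,\beta)$ are at most $(1+\epsilon)H+O(1)$.
\end{thm}

We keep the notation of Lemma \ref{lem:refine}. Let $b=\E[a^3]$ and $b'=\E[g^3]$ be the old and new mean cube densities. Each $z_j$ is uniform on $G$, so $\E[g(z_j)^3]=b'$. The first increment gets the iteration started.

\begin{lem}\label{lem:small}
If $b\ge1.9\beta$, then $b'\ge5b/4$.
\end{lem}

\begin{proof}
For nonnegative reals $a,w_0,w_1,w_2$ we claim that
\begin{equation}\label{eq:tangent}
w_0w_1w_2\ge a^3+\frac52a^2\sum_i(w_i-a)-\frac12\sum_i(w_i^3-a^3).
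\end{equation}
This is clear for $a=0$, so by scaling we may take $a=1$. With $s_i=w_i-1\ge-1$, the claim becomes
\[
s_0s_1+s_1s_2+s_2s_0+s_0s_1s_2\ge-\frac12\sum_is_i^2(s_i+3).
\]
The left side is at least $-\frac12\sum s_i^2-\frac13\sum|s_i|^3$, and $s_i+3\ge1+|s_i|$. This proves \eqref{eq:tangent}.

Apply it with $a=a(x)$ and $w_i=g(z_i)$, and take expectations. Lemma \ref{lem:refine} gives
\[
1.1\beta\ge b-\tfrac{15}2\eta-\tfrac32(b'-b).
\]
Hence $b'-b\ge\frac23(b-1.175\beta)\ge b/4$.
\end{proof}

For the main increment we use sampling and deletion, in the manner of Varnavides \cite{Var} and of Fox and Lov\'asz \cite{FL}. A finite set becomes progression-free after one point is deleted from each of its nontrivial $3$-APs. In vector spaces this gives the following standard bound.

\begin{lem}\label{lem:supersat}
Suppose a subset $S$ of an affine space over $\F_p$ has $3$-AP density at most $\lambda$, trivial progressions included. Then $S$ has density at most $2p\lambda^{\gamma/(1+\gamma)}$.
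\end{lem}

\begin{proof}
We may assume $0<\lambda\le1$. Pull $S$ back along a uniformly random affine map from $\F_p^k$. Each nontrivial $3$-AP is sent to a uniformly random $3$-AP. So deletion shows that the density of $S$ is at most $p^{-\gamma k}+p^k\lambda$. Take the largest $k\ge0$ with $p^k\le\lambda^{-1/(1+\gamma)}$.
\end{proof}

\begin{lem}\label{lem:large}
Let $u=\log(b/\beta)$ and $u'=\log(b'/\beta)$. If $u\ge9$, then $u'\ge u+\Delta(u)-O(1)$.
\end{lem}

\begin{proof}
Put $R=b/\beta\le1/\beta$. In the integer case let $M=\lfloor R/320\rfloor$, so $1\le M\le L$. Let $X=g(z_j)$ for an independent uniformly random $j\in\{0,\dots,M-1\}$, and put
\[
\lambda(x)=M^{-2}\sum_{(i,j,k)}\E[g(z_i)g(z_j)g(z_k)\mid x],
\]
where the sum is over the nontrivial $3$-APs in $\{0,\dots,M-1\}$. In the vector space case let $X=g(z_0)$ and $\lambda(x)=\E[g(z_0)g(z_1)g(z_2)\mid x]$. In both cases put $Y(x)=\E[X^3\mid x]$. Then $\E[Y]=b'$ and $\E[\lambda]\le1.1\beta$.

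Call $x$ \emph{good} if $a(x)^3\ge b/4$ and $\lambda(x)\le5a(x)^3/R$. The other points contribute at most $b/4+1.1\beta R/5<b/2$ to $\E[a^3]$. So it suffices to show that
\begin{equation}\label{eq:goal}
Y(x)\ge\Omega(2^{\Delta(u)})\,a(x)^3\qquad\text{for every good }x.
\end{equation}
Fix a good $x$, condition on it, and drop it from the notation. Since $a\ge b/4\ge4\eta$, Lemma \ref{lem:refine} gives
\[
\frac{3a}4\le\E[X]=\int_0^\infty\PP(X\ge t)\,dt.
\]
For any $t_1>0$, the range $t\ge t_1$ contributes at most $Y/(2t_1^2)$, by Markov's inequality.

In the integer case put $\mu=r_3(M)/M$. Deletion applied to $\{j<M:g(z_j)\ge t\}$ gives $\PP(X\ge t)\le\mu+M\lambda/t^3$. Using this for $a/4\le t\le t_1$, we obtain
\[
\frac{3a}4\le\frac a4+\mu t_1+\frac{8M\lambda}{a^2}+\frac Y{2t_1^2}.
\]
The third term is at most $a/8$. Taking $t_1=a/(4\mu)$ gives $Y\ge a^3/(64\mu^2)$. By \eqref{eq:psi} we have $\log(1/\mu)\ge\psi(u)-O(1)$, and \eqref{eq:goal} follows.

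In the vector space case $B(\Gamma,\rho)$ and $D$ are the same subspace. So $z_0$ is uniform on $x+D$, and $\lambda$ is the $3$-AP density of $g$ on this coset. The subset of the coset on which $g\ge t$ has $3$-AP density at most $\lambda/t^3$. Let $s=3\gamma/(1+\gamma)$, which is less than $3/4$ by \eqref{eq:gamma}. Lemma \ref{lem:supersat} gives $\PP(X\ge t)\le2p\lambda^{s/3}t^{-s}$, and therefore
\[
\frac{3a}4\le8p\lambda^{s/3}t_1^{1-s}+\frac Y{2t_1^2}.
\]
Taking $t_1=(Y/a)^{1/2}$ and using $\lambda\le5a^3/R$, we get
\[
1\le32p\,(5/R)^{s/3}(Y/a^3)^{(1-s)/2}.
\]
Since $2s/(3(1-s))=2\gamma/(1-2\gamma)$, this is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $s=\lceil(1+\epsilon)H\rceil+C$, where $C$ is a large constant. Let $N\ge\Tow(s+C,1/\beta)$, with $N=p^n$ in the vector space case. Suppose that $A$ is a set of density at least $\alpha$ in which every nonzero difference occurs in fewer than $\beta N$ progressions. Passing to a subset, we may assume $|A|=\lceil\alpha N\rceil$.

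In the vector space case let $f$ be the characteristic function of $A$. In the integer case choose a prime $q$ with $N<q\le1.01N$, and let $f$ be the characteristic function of $A$ in $\Z_q$. An element of $B(\Gamma_0,\rho_0)$ is represented by an integer $d$ with $|d|\le\beta q/400$, and at most $2|d|$ progressions with this difference wrap around. So in both cases $f$ satisfies \eqref{eq:unpopular}, and $\alpha/1.01\le\E[f]\le2\alpha$. Consequently every frame has
\[
1.9\beta\le(\alpha/1.01)^3\le b\le2\alpha.
\]

Lemma \ref{lem:frame} provides a frame of complexity $T_0=\beta^{-O(1)}$. Apply Lemma \ref{lem:refine} repeatedly. The complexities satisfy $T_{i+1}\le2^{T_i^3}$, and hence $6T_{i+1}^3\le2^{6T_i^3}$. So $6T_i^3\le\Tow(i+O(1),1/\beta)$, and $G$ is large enough for $s$ applications.

Let $u_i=\log(b_i/\beta)$, where $b_i$ is the mean cube density of the $i$th frame. Then $u_--0.1\le u_i\le u_++1$, so $\Phi(u_s)-\Phi(u_0)\le H+O(1)$. By Lemma \ref{lem:small}, each step increases $u_i$ by at least $\log(5/4)$. So after $O(1)$ steps, Lemmas \ref{lem:large} and \ref{lem:clock} show that each step increases $\Phi(u_i)$ by at least $1/(1+\epsilon)$. Thus $s\le(1+\epsilon)H+O(1)$, which is a contradiction if $C$ is large.
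\end{proof}

\section{Lower bound}\label{sec:lower}

It remains to prove Theorem \ref{thm:poly} and the following statement. We may assume $\epsilon<1$.

\begin{thm}\label{thm:lower}
The heights $h(\alpha,\beta)$ and $h_p(\alpha,\beta)$ are at least $(1-\epsilon)H-O(1)$.
\end{thm}

We work in cyclic groups of odd order in the integer case, and in vector spaces over $\F_p$ otherwise. For a set $A$ of density $\delta>0$, let
\[
R_d(A)=\Lambda_d(A)/\delta^3,\qquad R(A)=\max_{d\ne0}R_d(A).
\]
Random sparsification hardly changes these ratios. So it is enough to find a set of density at least $2\alpha$, in a very large group, with $R(A)$ well below $\beta/\alpha^3$.

\vspace{0.1cm}
\noindent\textbf{Construction idea.} Suppose $A\subset G$ has density $\delta$ and $R(A)\le\theta$. We pass to an exponentially larger group $G'$ with a subgroup $K$ such that $G'/K=G$. In each coset of $K$ that lies over $A$, we place an independent random set with few progressions. For a difference outside $K$, the three terms lie in different cosets, and the expected ratio does not change. For a difference in $K$, the ratio starts at $\delta^{-2}$, so the random sets have to reduce it by the factor $2^w=\delta^{-2}/\theta$. The density this costs raises $w$ by about $\Delta(w)$, which matches Lemma \ref{lem:large}. We use concentration to control all differences at once, and this requires $|G|$ to be a large power of $2^w$ from the outset. In the integers, a progression-free set is dense enough to serve as the first level. In vector spaces, Theorem \ref{thm:poly} takes its place.

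\subsection{Random sets with few progressions}

\begin{lem}\label{lem:gadget}
Let $w$ be sufficiently large. Let $K$ be a cyclic group of prime order in the integer case, or a vector space over $\F_p$ otherwise, with $|K|\ge2^{4w}$. There is a random subset $S$ of $K$, with translation-invariant distribution and nonrandom density $\tau$, such that $\E[R_d(S)]\le2^{-w}$ for every $d\ne0$. Moreover, $w'=w+2\log(1/\tau)$ satisfies
\[
w'\le3w\qquad\text{and}\qquad\Phi(w')\le\Phi(w)+1+\epsilon.
\]
\end{lem}

\begin{proof}
We will obtain $2\log(1/\tau)\le(1+o(1))\Delta(w)$ as $w\to\infty$. The two inequalities for $w'$ then follow from \eqref{eq:roth}, \eqref{eq:gamma} and Lemma \ref{lem:clock}.

In the vector space case, let $k$ be least such that $r_3(\F_p^k)^2/p^k\ge2^w$. Then
\[
\log(p^k)=(1+o(1))\frac w{1-2\gamma}\le4w.
\]
Let $S$ be the preimage of a largest progression-free subset of $\F_p^k$ under a uniformly random surjective affine map $K\to\F_p^k$. Then $\tau=p^{-(\gamma+o(1))k}$, as required. The ratio $R_d(S)$ is zero unless the linear part of the map sends $d$ to zero. That event has probability at most $p^{-k}$, and on it $R_d(S)=\tau^{-2}$. So $\E[R_d(S)]\le\tau^{-2}p^{-k}\le2^{-w}$.

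In the integer case write $K=\Z_q$, and let $M=\lfloor2^{w+3\psi(w)}\rfloor$, so $q\ge16M$. Take a largest progression-free set $P\subset\{1,\dots,M\}$. By Lemma \ref{lem:clock}, $|P|/M=2^{-(1+o(1))\psi(w)}$. Put $m=\lfloor q/(8M)\rfloor$ and
\[
S_0=\{2mt+j:t\in P,\ 0\le j<m\}\subset\Z_q.
\]
Its density is $\tau=|P|m/q\ge|P|/(16M)$, as required. The elements of $S_0$ lie in $(0,q/2)$, so a $3$-AP in $S_0$ is a $3$-AP of integers. Since $|j_1-2j_2+j_3|<2m$, the three values of $t$ also form a $3$-AP, and hence are equal. Thus $S_0$ has at most $|P|m(m-1)$ nontrivial $3$-APs. Let $S$ be the image of $S_0$ under a uniformly random invertible affine map of $\Z_q$. For $d\ne0$,
\[
\E[R_d(S)]\le\frac{|P|m(m-1)}{q(q-1)\tau^3}\le\frac q{|P|^2m}\le\frac{16M}{|P|^2}=2^{-w-(1+o(1))\psi(w)}\le2^{-w}.\qedhere
\]
\end{proof}

\subsection{The first level}

To prove Theorem \ref{thm:poly} we reverse the order of the construction. At each step the set built so far is placed inside the cosets, and a new progression-free set chooses which cosets are used.

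\begin{proof}[Proof of Theorem \ref{thm:poly}]
Choose a progression-free set in some $\F_p^{k_0}$ of size $p^{(1-\gamma')k_0}$, where $0<\gamma'<1$ and $c\gamma'<1$. Fix an integer $s>c\gamma'(s+1)$. Let $k$ be a large multiple of $k_0$, and put $M=p^k$. A power of the chosen set is a progression-free set $P\subset\F_p^k$ of size $M^{1-\gamma'}$. Put $n_i=K(s+1)k+(i+1)k$ and $n=n_s$.

For $0\le i\le s$ we construct $A_i\subset\F_p^{n_i}$ of density $M^{-\gamma'(i+1)}$ with two properties:
\begin{enumerate}
\item $\Lambda_d(A_i)=0$ for all $d$ outside a subspace $W_i$ of codimension $k$;
\item $\Lambda_d(A_i)\le((p+n)/M)^i$ for all $d\ne0$.
\end{enumerate}
Take $A_0=P\times\F_p^{n_0-k}$. Given $A_i$, choose independent uniformly random invertible linear maps $U_x$ of $\F_p^{n_i}$, for $x\in P$, and put
\[
A_{i+1}=\bigcup_{x\in P}\{x\}\times U_xA_i.
\]
This set has the required density. As $P$ is progression-free, the first property holds with $W_{i+1}=\{0\}\times\F_p^{n_i}$. For nonzero $e\in\F_p^{n_i}$,
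\begin{equation}\label{eq:inside}
\Lambda_{(0,e)}(A_{i+1})=\frac1M\sum_{x\in P}\Lambda_{U_x^{-1}e}(A_i).
\end{equation}
A term of this sum vanishes unless $U_x^{-1}e\in W_i$. These events are independent, and each has probability at most $1/M$. Since $|P|\le M$, the probability that at least $p+n$ of them occur is at most $1/(p+n)!<p^{-n}$. So the maps can be chosen such that, for every $e\ne0$, fewer than $p+n$ terms in \eqref{eq:inside} are nonzero. This gives the second property.

The set $A_s$ has density $\delta=M^{-\gamma'(s+1)}$, and $p^n\ge\delta^{-K}$. As $n=O(k)$ and $s>c\gamma'(s+1)$, we have $((p+n)/M)^s\le\delta^c$ once $k$ is large. Finally, as $k$ runs through the multiples of $k_0$, the densities $\delta$ form a geometric progression. So we can arrange $\Omega(\delta_0)\le\delta\le\delta_0$.
\end{proof}

\begin{lem}\label{lem:seed}
For all sufficiently large $v$ there are a group $G_0$ and a set $A_0\subset G_0$ of density $\delta_0$ with $R(A_0)\le2^{-v}$, such that $w_0=v+2\log(1/\delta_0)$ satisfies
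\[
|G_0|\ge2^{36w_0}\qquad\text{and}\qquad\Phi(w_0)\le\Phi(v)+O(1).
\]
\end{lem}

\begin{proof}
In the integer case let $M=\lfloor2^{72v}\rfloor$ and $G_0=\Z_{2M+1}$. Let $A_0$ be a largest progression-free subset of $\{1,\dots,M\}$. It remains progression-free in $G_0$, so $R(A_0)=0$. By \eqref{eq:psi},
\[
\log(1/\delta_0)\le\psi(72v)+O(1)=O(\psi(v)).
\]
Hence $w_0=v+O(\psi(v))\le2v$, and both inequalities follow.

In the vector space case, \eqref{eq:gamma} allows us to fix $c$ with $3<c<1/\gamma$. Theorem \ref{thm:poly}, with $K=\lceil36(c-1)\rceil$, gives a set whose density $\delta_0$ satisfies
\[
v\le(c-3)\log(1/\delta_0)\le v+O(1).
\]
Then $R(A_0)\le\delta_0^{c-3}\le2^{-v}$ and $w_0\le(c-1)\log(1/\delta_0)=O(v)$. Again both inequalities follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

We use the bounded differences inequality \cite{McD} in the following form. Suppose a random variable is a function of at most $n$ independent choices, and altering one choice changes it by at most $3/n$. Then it deviates from its mean by more than $n^{-1/4}$ with probability at most $2\exp(-2\sqrt n/9)$.

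\subsubsection{The construction}

Let $v=u_-+C_1$, where $C_1\ge5$ is a large constant, and put $\theta=2^{-v}$. We construct sets $A_i\subset G_i$ of density $\delta_i$, starting from the set in Lemma \ref{lem:seed}. With $w_i=v+2\log(1/\delta_i)$, they will satisfy
\begin{equation}\label{eq:levels}
|G_i|\ge2^{36w_i},\qquad\Phi(w_i)\le\Phi(w_0)+(1+\epsilon)i,\qquad R(A_i)\le\theta\Big(1+\sum_{j<i}|G_j|^{-1/8}\Big).
\end{equation}

Suppose $A_i$ has been constructed. Choose a group $K$ of order between $2^{|G_i|^{1/4}}$ and a constant multiple of this. In the integer case let $K$ have prime order, and let $G_{i+1}$ be the cyclic group of order $|G_i||K|$. In the vector space case let $K$ be a vector space and $G_{i+1}=G_i\times K$. In both cases $K$ is a subgroup of $G_{i+1}$ with quotient $G_i$. As $C_1$ is large, $|K|\ge|G_i|^2\ge2^{4w_i}$.

Identify each coset of $K$ with $K$ by a translation. In each coset lying over a point of $A_i$, place an independent copy of the random set $S$ from Lemma \ref{lem:gadget}, taken with $w=w_i$. Let $A_{i+1}$ be the union of these copies.

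\subsubsection{The proof}

We first check that \eqref{eq:levels} persists with positive probability. We have $\delta_{i+1}=\delta_i\tau$, so $w_{i+1}=w_i+2\log(1/\tau)$. The first two conditions follow from Lemma \ref{lem:gadget} and the inequality $|G_{i+1}|\ge|G_i|^3$.

If $d\notin K$, then the terms of a $3$-AP with difference $d$ lie in three different cosets, because $|G_i|$ is odd. Each point of $K$ belongs to $S$ with probability $\tau$. Writing $\bar d$ for the image of $d$ in $G_i$, we get
\[
\E[R_d(A_{i+1})]=R_{\bar d}(A_i)\le R(A_i).
\]
If $d\in K\setminus\{0\}$, then
\[
\E[R_d(A_{i+1})]=\delta_i^{-2}\,\E[R_d(S)]\le\delta_i^{-2}2^{-w_i}=\theta.
\]
Altering the set in one coset changes $\Lambda_d(A_{i+1})$ by at most $3/|G_i|$. Also $\log|G_{i+1}|=O(|G_i|^{1/4})$. So the bounded differences inequality and a union bound give an outcome in which every $\Lambda_d(A_{i+1})$ is within $|G_i|^{-1/4}$ of its mean. Since $\delta_{i+1}^{-2}=\theta2^{w_{i+1}}\le\theta2^{3w_i}$, the resulting error in $R_d(A_{i+1})$ is at most
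\[
|G_i|^{-1/4}\delta_{i+1}^{-3}\le\theta\,2^{9w_i/2}|G_i|^{-1/4}\le\theta|G_i|^{-1/8}.
\]
This proves the third condition. In particular, $R(A_i)\le2\theta$ for all $i$.

We now decide where to stop. We have $\Phi(w_0)\le\Phi(u_-)+C_2$ for a constant $C_2$. Let
\[
s=\left\lfloor\frac{H-C_2}{1+\epsilon}\right\rfloor.
\]
If $s<0$ there is nothing to prove. Otherwise \eqref{eq:levels} gives $w_s\le u_+$. As $u_+=u_-+2\log(1/\alpha)$, this implies $\delta_s\ge2\alpha$.

Next we estimate the size of the group. The numbers $y_i=|G_i|^{1/8}$ satisfy $y_0\ge2^{u_-}$ and $y_{i+1}\ge2^{y_i^2/8}\ge2^{y_i}$. So $y_s\ge\Tow(s,2^{u_-})$. Let $j\ge2$ be least such that $\Tow(j-2,1)\ge2u_+/u_-$. By \eqref{eq:ratio}, $j=O(\log(H+2))$. The number $\Tow(j-2,u_-)$ is at least both $u_-$ and $2u_+/u_-$. Hence
\[
\Tow(j,u_-)\ge\Tow(j-2,u_-)^2\ge2u_+\ge\log(1/\beta).
\]
If $s<j$, then $H=O(1)$ and we are done. Otherwise
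\begin{equation}\label{eq:size}
|G_s|\ge\Tow(s-j,1/\beta)^8\ge\beta^{-8}.
\end{equation}

Finally, form $A$ by keeping each element of $A_s$ independently with probability $2\alpha/\delta_s$. The expected density of $A$ is $2\alpha$. For $d\ne0$,
\[
\E[\Lambda_d(A)]=8\alpha^3R_d(A_s)\le16\alpha^3\theta\le\beta/2.
\]
By the bounded differences inequality and \eqref{eq:size}, there is an outcome in which all these quantities are within $\beta^2$ of their means. Then $A$ has density at least $\alpha$, and $\Lambda_d(A)<\beta$ for every $d\ne0$.

In the vector space case this shows $p^{n_p(\alpha,\beta)}>|G_s|$. In the integer case, identify $G_s$ with $\{1,\dots,|G_s|\}$. A nontrivial $3$-AP of integers in $A$ is also a nontrivial $3$-AP in $G_s$, so $N(\alpha,\beta)>|G_s|$. By \eqref{eq:size}, in both cases the height is at least
\[
s-j\ge\frac H{1+\epsilon}-O(\log(H+2))\ge(1-\epsilon)H-O(1).
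\]
This proves Theorem \ref{thm:lower}, and with it Theorems \ref{thm:Z} and \ref{thm:V}.\qed

\end{document}
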